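# Stable and Efficient Correction of Sparse Errors over the Reals up to the Singleton Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We design $p$ real linear sensors from which a state in $\mathbb R^n$ can be reconstructed when all readings are noisy and any $s$ of them are arbitrarily corrupted, provided that $n+2s\le(1-\varepsilon)p$. The decoder runs in polynomial time and amplifies the noise by a factor depending only on $\varepsilon$. No decoder can succeed when $n+2s>p$. As a consequence, $2s+\varepsilon p$ measurements suffice for stable, polynomial-time recovery of every $s$-sparse vector in $\mathbb R^p$. The sensors sample meromorphic functions on a Riemann surface modeled on an expander graph.

## I. Introduction

Secure estimation, error correction over the reals and compressed sensing share one task: separating a linear signal from sparse errors of arbitrary size [1]–[3]. A solution should use little redundancy, tolerate small dense noise, and run in polynomial time. Each pair of these requirements can be met. To our knowledge it has remained open whether all three can be met at once, for worst-case errors on a constant fraction of the coordinates.

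In this paper we show that they can. Our redundancy is $2s+\varepsilon p$, and $2s$ is necessary even without noise.

The existing efficient decoders fall into two classes: 1) algebraic decoders and 2) decoders based on convex optimization, thresholding or expanders.

The first class, Prony's method and real Reed–Solomon codes [4], attains redundancy $2s$. Its Vandermonde matrices are exponentially ill conditioned when the errors cluster [5].

The second class [2], [6]–[8] is stable, but its guarantees require redundancy at least of order $s\log(p/s)$. For $\ell_1$ minimization the logarithm is necessary for every matrix [9], and with Gaussian sensors $\ell_1$ decoding fails beyond $s\approx0.239p$ at any rate [10].

Gaussian matrices do permit stable decoding with redundancy $2s+\varepsilon p$ [11], but the known decoders take exponential time. The lower bounds of order $s\log(p/s)$ for stable recovery [12] do not exclude this, since their constants deteriorate with the noise amplification. For random signals with a known prior, spatial coupling reaches the information-theoretic limit efficiently [13], [14], without a guarantee for all signals. Over finite alphabets, expander codes approach the Singleton bound by bundling many symbols into one [15], which a linear code with scalar real symbols cannot do.

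Our decoder's second stage uses the method of Shoukry and Tabuada [1]. They estimate the state and the attack jointly by alternating gradient steps with a projection on sparse vectors. A restricted eigenvalue ties the unknown error to a computable residual, which tells the algorithm when it has made progress. In [1] the sensors are given, and the restricted eigenvalue must exceed $4/9$ of the largest eigenvalue. We design sensors for which the scheme works with an arbitrarily small constant restricted eigenvalue.

Our contributions are these:

- We construct real algebraic-geometry codes obeying a dimension-free inequality: a codeword that is small at slightly more points than its degree is small almost everywhere.
- We show that one singular value computation then reduces the attack to an arbitrarily small fraction of the sensors, after which the descent of [1] converges.
- We deduce uniform $\ell_2/\ell_2$ sparse recovery from $2s+\varepsilon p$ measurements.

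Several ingredients are classical: codes from curves [16], error locators [17], surfaces built from cubic expanders [18], the truncation method for elliptic equations [19], and Kashin subspaces [20]. The advantage of thresholding at an enlarged sparsity level is from [21].

Section II states the problems and Section III constructs the sensors. Section IV presents the decoder and Section V treats sparse recovery. Section VI discusses computing the matrices, and Section VII concludes.

## II. The Stable Decoding Problem

### A. Notation

We write $\|\cdot\|$ for the Euclidean norm and the induced matrix norm, and $f\circ g$ for the coordinatewise product. A vector is $s$-sparse if it has at most $s$ nonzero entries. The subscript $J$ keeps the entries or rows indexed by $J$. The letter $c$ denotes a large absolute constant that may change between occurrences.

We count exact arithmetic operations on real numbers. A decoder may use fixed matrices that depend only on the design parameters.

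### B. Measurement and Attack Model

The measurements are
$$y=Cx+e+w,\tag{1}$$
where $C\in\mathbb R^{p\times n}$ has orthonormal columns and $n,s\ge1$. The attack $e$ is $s$-sparse. The state $x$, the attack and the noise $w$ are otherwise arbitrary and may depend on $C$.

Even when $w=0$, the state is determined only if $C$ keeps rank $n$ after any $2s$ rows are deleted. This is the $2s$-sparse observability of [1] for one time sample. It forces the Singleton bound $n+2s\le p$.

**Problem II.1 (Stable decoding).** Given $\varepsilon>0$, find a constant $K$ with the following property. For all large $p$ and all $n+2s\le(1-\varepsilon)p$, there are a matrix $C$ and a polynomial-time decoder that, given $y$ and a tolerance $\eta>0$, always returns $\hat x$ with
$$\|\hat x-x\|\le K\|w\|+\eta.\tag{2}$$

**Problem II.2 (Stable sparse recovery).** Obtain the analogous guarantee for recovering $s$-sparse vectors in $\mathbb R^p$ from $2s+\varepsilon p$ noisy linear measurements.

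## III. Sensors with a Dimension-Free Restricted Eigenvalue

Fix an integer $T\ge30$. Until the proof of Theorem IV.1 we assume that $p=NT$, with $N$ large and even.

### A. The Surface

Let $G$ be a simple 3-regular graph on $N$ vertices satisfying
$$\sum_v(a_v-\bar a)^2\le c\sum_{vv'\in G}(a_v-a_{v'})^2\qquad(a\in\mathbb R^N),\tag{3}$$
where $\bar a$ is the mean of $a$. Such graphs can be constructed in polynomial time for all large even $N$ [22]. At each vertex, label the three edges $1,2,3$.

Fix a small absolute constant $t\le1/25$. Let $P$ be the Riemann sphere, with coordinate $\zeta$, minus six open disks of radius $t$ centered at $\pm i,\pm2i,\pm3i$. We call these disks holes. Take a copy $P_v$ for each vertex.

For an edge labeled $k$ at $v$ and $k'$ at $v'$, glue two pairs of boundary circles of $P_v$ and $P_{v'}$ by
$$(\zeta-ik)(\zeta'-ik')=t^2,\qquad(\zeta+ik)(\zeta'+ik')=t^2.$$
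The result is a compact connected Riemann surface $X$. Its Euler characteristic is $-4N$, so its genus is $2N+1$. The gluing rules are symmetric under conjugation. Hence $\zeta\mapsto\bar\zeta$ on each piece defines an antiholomorphic involution $\tau$ of $X$.

The *sample points* are $\zeta=1/T,2/T,\dots,1$ on each piece. There are $p$ of them, all fixed by $\tau$.

**Definition III.1 (Sample spaces).** Let $L_D$ be the space of meromorphic functions on $X$ whose poles lie among the $N$ points $\zeta=\infty$ and have order at most $D$. Let $\mathcal L_D\subset\mathbb R^p$ consist of the vectors of sample values of those $f\in L_D$ that satisfy $f(\tau(\cdot))=\overline{f(\cdot)}$.

**Proposition III.2 (Products and dimension).** *We have $\mathcal L_D\circ\mathcal L_{D'}\subset\mathcal L_{D+D'}$. If $D<T$, then $\dim\mathcal L_D\ge(D-2)N$.*

*Proof.* Pole orders add under multiplication, which gives the inclusion. Riemann's inequality gives $\dim_{\mathbb C}L_D\ge DN+1-(2N+1)$. The fixed space of the antilinear involution $f\mapsto\overline{f(\tau(\cdot))}$ has real dimension $\dim_{\mathbb C}L_D$. Sampling is injective, because a nonzero $f\in L_D$ has at most $DN<p$ zeros. ∎

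Give $P$ a fixed smooth conformal metric of area one that equals the same multiple of $|d\zeta|/|\zeta-a|$ near each hole, where $a$ is its center. The gluing maps preserve these metrics, so $X$ has a smooth metric of area $N$.

**Proposition III.3 (Poincaré inequality).** *If $\varphi$ is Lipschitz on $X$ and vanishes on at least half of its area, then $\int_X\varphi^2\le c\int_X|\nabla\varphi|^2$.*

*Proof.* Let $a_v$ be the mean of $\varphi$ on $P_v$. Each piece, and each union of two adjacent pieces, is a compact connected surface with smooth boundary. Only finitely many isometry types occur, independently of $N$. Their Poincaré inequalities give
$$\int_{P_v}(\varphi-a_v)^2\le c\int_{P_v}|\nabla\varphi|^2,\qquad(a_v-a_{v'})^2\le c\int_{P_v\cup P_{v'}}|\nabla\varphi|^2.$$
Summing and using (3) yields $\int(\varphi-\bar a)^2\le c\int|\nabla\varphi|^2$. The support assumption and Cauchy–Schwarz give $N\bar a^2\le\frac12\int\varphi^2$. Hence $\int\varphi^2\le2\int(\varphi-\bar a)^2$. ∎

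### B. Propagation of Smallness

A nonzero vector in $\mathcal L_D$ has at most $DN$ zeros. The next theorem is a quantitative form of this fact whose constant does not depend on $N$.

**Theorem III.4 (Propagation of smallness).** *Let $D\le T-2$ and $0<\beta<1$, and put*
$$\Lambda(\beta)=\exp\big(cT^3+cT\log(1/\beta)\big).$$
*Suppose $f\in\mathcal L_D$ satisfies $|f_j|\le\theta$ for more than $(D+1)N$ indices. Then $|f_j|\le\Lambda(\beta)\theta$ for all but at most $\beta p$ indices.*

*Proof.* Assume $f\ne0$ and identify it with its meromorphic function. Fix a smooth function $\psi$ on $\mathbb C$ equal to $0$ for $|\zeta|\le4$ and to $\log|\zeta|$ for $|\zeta|\ge5$. Using $\psi$ on each piece, set
$$u=\log|f|-D\psi.$$
Near a point at infinity, $u$ is the log-modulus of the holomorphic function $f/\zeta^D$. Thus $u$ is smooth outside a finite set, at which it tends to $-\infty$. Outside that set, $|\Delta u|=D|\Delta\psi|\le cT$.

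Let $M$ be a median of $u$ with respect to area. Write $[\varphi]_U=\int_U(\varphi^2+|\nabla\varphi|^2)$.

*Step 1: energy of truncations.* For $a\in\mathbb R$ and $H>0$, let $\varphi_{a,H}=\min\{(u-a)_+,H\}$. This function is Lipschitz and vanishes near the singularities of $u$. By Green's formula,
$$\int|\nabla\varphi_{a,H}|^2=\int\langle\nabla\varphi_{a,H},\nabla u\rangle=-\int\varphi_{a,H}\,\Delta u\le cTH\operatorname{area}\{u>a\}.\tag{4}$$

*Step 2: passing to sample points.* Around each sample point take the open coordinate disk $B$ of radius $1/(3T)$. These disks are disjoint. On each of them $f$ is holomorphic, $u=\log|f|$, and the metric is comparable to the Euclidean one.

Suppose a Lipschitz function $\varphi$ takes the value $H$ somewhere on every concentric circle in $B$. We claim that
$$H^2\le cT^2[\varphi]_B.\tag{5}$$
Indeed, for almost every circle $\Gamma$ of radius $r\in[1/(6T),1/(3T))$,
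$$H^2\le\frac1{2\pi r}\int_\Gamma\varphi^2+2\int_\Gamma|\varphi||\nabla\varphi|\le cT\int_\Gamma(\varphi^2+|\nabla\varphi|^2).$$
Integrating over $r$ gives (5).

*Step 3: small values.* The function $\varphi=H-\varphi_{M-H,H}$ vanishes where $u\ge M$. By (4) and Proposition III.3, $[\varphi]_X\le cTHN$.

Suppose $u\le M-H$ at a sample point and $f$ has no zero in its disk. The maximum principle for $1/f$ shows that $\varphi=H$ somewhere on every concentric circle. By (5), there are at most $cT^3N/H$ such points. Choose $H=H_1=cT^3$ so that this number is at most $N$. At most $DN$ disks contain a zero of $f$. Therefore
$$u\le M-H_1\ \text{ at no more than }(D+1)N\text{ sample points}.\tag{6}$$

*Step 4: large values.* For $a\ge M$, the function $\varphi_{a,H}$ vanishes where $u\le M$. By (4) and Proposition III.3,
$$H^2\operatorname{area}\{u>a+H\}\le[\varphi_{a,H}]_X\le cTH\operatorname{area}\{u>a\}.$$
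Take $H=H_2=2cT$ and iterate. This gives $\operatorname{area}\{u>M+kH_2\}\le2^{-k}N$ for all integers $k\ge0$.

If $u\ge M+(k+1)H_2$ at a sample point, the maximum principle shows that $\varphi_{M+kH_2,H_2}$ equals $H_2$ somewhere on every concentric circle. By (5),
$$u\ge M+(k+1)H_2\ \text{ at no more than }cT^22^{-k}N\text{ sample points}.\tag{7}$$
For $k=\lceil\log_2(cT/\beta)\rceil$ this number is at most $\beta p$.

Finally, the hypothesis and (6) give $e^{M-H_1}<\theta$. By (7), all but $\beta p$ samples satisfy $|f_j|\le e^{H_1+(k+1)H_2}\theta\le\Lambda(\beta)\theta$. ∎

### C. The Restricted Eigenvalue

Theorem III.4 allows a vector to carry its norm on a few exceptional coordinates. We exclude this at the cost of $N$ dimensions.

By the theorem of Kashin and Garnaev–Gluskin [20], a uniformly random subspace $\mathcal K\subset\mathbb R^p$ of codimension $N$ satisfies, with high probability,
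$$\|f\|\le c\sqrt{\log(ep/N)/N}\;\|f\|_1\qquad(f\in\mathcal K).$$
Fix such a subspace. Then $\|f\|_1\ge\kappa\sqrt p\,\|f\|$ on $\mathcal K$, where $\kappa=1/(cT)$.

**Proposition III.5 (Few small entries).** *There is $\gamma\in[e^{-cT^3},1]$, depending only on $T$, such that the following holds. If $D\le T-2$ and $0\ne f\in\mathcal L_D\cap\mathcal K$, then at most $(D+1)N$ entries satisfy $|f_j|\le\gamma\|f\|/\sqrt p$.*

*Proof.* Let $S=\{j:|f_j|>\kappa\|f\|/(2\sqrt p)\}$. Then
$$\kappa\sqrt p\,\|f\|\le\|f\|_1\le\tfrac12\kappa\sqrt p\,\|f\|+\sqrt{|S|}\,\|f\|,$$
so $|S|\ge\kappa^2p/4$. Put $\gamma=\kappa/(2\Lambda(\kappa^2/5))$. If the conclusion failed, Theorem III.4 would give $|S|\le\kappa^2p/5$, a contradiction. ∎

Now assume $n+2s+15N\le p$, and set
$$D_1=\lceil n/N\rceil+4,\qquad D_2=\lceil s/N\rceil+4.$$
Then
$$(D_1+D_2+5)N+s\le p.\tag{8}$$
By Proposition III.2, $\dim(\mathcal L_{D_1}\cap\mathcal K)\ge n$. **We take as columns of $C$ any $n$ orthonormal vectors in $\mathcal L_{D_1}\cap\mathcal K$.**

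**Proposition III.6 (Restricted eigenvalue).** *Let $\delta=\gamma^2/(9T)$. Let $|J|\ge p-(D_2+1)N$ and $Q=[\,C_J\ \ I\,]$. Every $z=(x,E)$ with $E$ $2N$-sparse satisfies $\|Qz\|^2\ge\delta\|z\|^2$.*

*Proof.* The case $x=0$ is immediate, so let $x\ne0$. The vector $E$ vanishes on at least $p-(D_2+3)N$ indices of $J$. By Proposition III.5 and (8), at least $N$ of these satisfy $|(Cx)_j|>\gamma\|x\|/\sqrt p$. Thus $\|Qz\|\ge\gamma\|x\|/\sqrt T$. Since $\|E\|\le\|Qz\|+\|x\|$, we obtain
$$\|z\|\le\|Qz\|+2\|x\|\le3\sqrt T\,\|Qz\|/\gamma.\qquad∎$$

## IV. Projected Gradient Descent with an Error Locator

### A. The Algorithm

The decoder first finds a vector $\sigma$ that nearly annihilates the attack, and discards the sensors at which $|\sigma_j|$ is smallest. It then runs projected gradient descent on the remaining set $J$.

With $Q=[\,C_J\ \ I\,]$, the computable residual is
$$V(\hat z)=\|y_J-Q\hat z\|.$$
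The projection $\Pi$ leaves the state component of $\hat z$ unchanged. In the attack component it keeps the $N$ entries of largest magnitude and sets the others to zero. Let $k_0=\lceil(8/\delta)\ln(6/\sqrt\delta)\rceil$.

**Algorithm 1.**

1. Find a unit vector $\sigma\in\mathcal L_{D_2}\cap\mathcal K$ minimizing $\operatorname{dist}(\sigma\circ y,\mathcal L_{D_1+D_2})$ to within a factor of two.
2. Discard the $(D_2+1)N$ indices with smallest $|\sigma_j|$. Call the remaining set $J$, and initialize $\hat z=0$.
3. While $V(\hat z)>\sqrt\delta\,\eta$:
   - Obtain $\hat z'$ from $\hat z$ by $k_0$ applications of $z\mapsto\Pi\big(z+\tfrac12Q^T(y_J-Qz)\big)$.
   - If $V(\hat z')>V(\hat z)/2$, leave the loop. Otherwise set $\hat z=\hat z'$.
4. Return the state component of $\hat z$.

The objective in line 1 is the norm of a linear function of $\sigma$, so that line asks for an approximate smallest singular vector.

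### B. Convergence of the Algorithm

**Theorem IV.1 (Stable decoding up to the Singleton bound).** *Let $0<\varepsilon<1$, let $p$ be sufficiently large in terms of $\varepsilon$, and let $n+2s\le(1-\varepsilon)p$. There is $C\in\mathbb R^{p\times n}$ with orthonormal columns such that Algorithm 1 satisfies (2) for all $x$, all $w$ and all $s$-sparse $e$, with*
$$K\le\exp(c/\varepsilon^4).$$
*The algorithm uses one approximate singular vector computation on a matrix of size at most $p\times p$, and $O_\varepsilon\big(p^3+p^2\log(2+\|y\|/\eta)\big)$ further operations.*

**Remark IV.2.** The decoder needs no knowledge of $\|w\|$. The test in line 3 detects when the noise level has been reached.

We examine the locator, the projection and the gradient step in turn. Set $\beta=\delta^2/(256T)$.

#### 1) Effect of the locator

**Proposition IV.3.** *The set $J$ computed in line 2 satisfies*
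$$y_J=C_Jx+e'+w',$$
*where $e'$ has at most $2\beta p=\delta^2N/128$ nonzero entries and $\|w'\|\le e^{cT^4}\|w\|$.*

*Proof.* The space $\mathcal L_{D_2}\cap\mathcal K$ has dimension at least $s+N$. It therefore contains orthonormal vectors $\sigma^1,\dots,\sigma^N$ that vanish on the support of $e$. They satisfy
$$\sum_i\|\sigma^i\circ w\|^2=\sum_jw_j^2\sum_i(\sigma^i_j)^2\le\|w\|^2.$$
Moreover, $\sigma^i\circ y-\sigma^i\circ w=\sigma^i\circ Cx\in\mathcal L_{D_1+D_2}$. Hence the minimum in line 1 is at most $\|w\|/\sqrt N$. For the computed $\sigma$, there is thus $\omega\in\mathcal L_{D_1+D_2}$ with $\|\sigma\circ y-\omega\|\le2\|w\|/\sqrt N$.

Define
$$g=\sigma\circ Cx-\omega\in\mathcal L_{D_1+D_2},\qquad h=(\sigma\circ y-\omega)-\sigma\circ w.$$
Then $h=g+\sigma\circ e$. By Cauchy–Schwarz,
$$\|h\|_1\le(2\sqrt T+1)\|w\|\le3\sqrt T\,\|w\|.$$

Put $\theta=3\sqrt T\,\|w\|/N$. At most $N$ entries of $h$ exceed $\theta$ in magnitude, and $g=h$ off the support of $e$. So $|g_j|\le\theta$ for at least $p-s-N$ indices. By (8), this is more than $(D_1+D_2+1)N$. Theorem III.4 gives $|g_j|\le\Lambda(\beta)\theta$ outside $\beta p$ indices.

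Also $|h_j|\le3\sqrt T\,\|w\|/(\beta p)$ outside $\beta p$ indices. Consequently, outside a set $F$ of size at most $2\beta p$,
$$|\sigma_je_j|\le\frac{K_0\|w\|}{p},\qquad K_0=\frac{3\sqrt T}{\beta}+3T^{3/2}\Lambda(\beta).$$

Proposition III.5 gives $|\sigma_j|>\gamma/\sqrt p$ for every $j\in J$. Therefore $\|e_{J\setminus F}\|\le K_0\|w\|/\gamma$. Let $e'$ be the part of $e_J$ supported in $F$, and absorb the rest into $w'$. Then $\|w'\|\le(1+K_0/\gamma)\|w\|$. Since $\beta\ge e^{-cT^3}$, this factor is at most $e^{cT^4}$. ∎

The order of the choices matters here. The eigenvalue $\delta$ depends only on $T$, and $\beta$ is chosen afterwards. We can therefore make the surviving attack small compared with $\delta$.

As in [1], we measure progress by the true error
$$W(z)=\|z-z^*\|,\qquad z^*=(x,e').$$

#### 2) Effect of the projection

**Proposition IV.4.** *Every $z$ satisfies $W(\Pi z)\le(1+\delta/8)W(z)$.*

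*Proof.* Let $E$ be the attack component of $z$ and $S$ the set of $N$ retained indices. Let $S^*$ be the support of $e'$, and let $k=|S^*|\le\delta^2N/128$. The attack component of $\Pi z-z^*$ is
$$(E-e')_{S\cup S^*}-E_{S^*\setminus S},$$
with both terms extended by zeros. Hence $W(\Pi z)\le W(z)+\|E_{S^*\setminus S}\|$.

Discarded entries are no larger than retained ones, and $e'$ vanishes on $S\setminus S^*$. Thus
$$\|E_{S^*\setminus S}\|^2\le\frac{k}{N-k}\|E_{S\setminus S^*}\|^2\le\frac{\delta^2}{64}W(z)^2.\qquad∎$$

#### 3) Effect of a gradient step

**Proposition IV.5.** *If the attack component of $z$ is $N$-sparse, then*
$$W\big(z+\tfrac12Q^T(y_J-Qz)\big)\le(1-\delta/4)W(z)+\|w'\|.$$

*Proof.* The attack component of $d=z^*-z$ is $2N$-sparse. After the step, the error is $(I-\frac12Q^TQ)d-\frac12Q^Tw'$. Since $\|Q\|^2\le2$, Proposition III.6 gives
$$\|(I-\tfrac12Q^TQ)d\|^2\le\|d\|^2-\tfrac12\|Qd\|^2\le(1-\delta/2)\|d\|^2.$$
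Taking square roots and using $\frac12\|Q^Tw'\|\le\|w'\|$ proves the claim. ∎

### C. Stability of the Algorithm

*Proof of Theorem IV.1.* Let $T=\lceil30/\varepsilon\rceil$, and let $N$ be the largest even integer with $NT\le p$. For large $p$ we have $n+2s+15N\le NT$. Use the construction of Section III for the first $NT$ rows of $C$. Set the other rows to zero and ignore their readings.

By Propositions IV.4 and IV.5, each application of the map in line 3 replaces $W$ by at most $(1-\delta/8)W+2\|w'\|$. By the choice of $k_0$,
$$W(\hat z')\le\frac{\sqrt\delta}{6}W(\hat z)+\frac{16}{\delta}\|w'\|.$$
Every iterate has an $N$-sparse attack component. Proposition III.6 therefore relates the two error measures:
$$\sqrt\delta\,W-\|w'\|\le V\le\sqrt2\,W+\|w'\|.\tag{9}$$
Combining these inequalities gives
$$V(\hat z')\le\tfrac14V(\hat z)+\frac{24}{\delta}\|w'\|.$$

If the loop ends because $V$ fails to halve, then $V(\hat z)\le96\|w'\|/\delta$. By (9), $W(\hat z)\le97\|w'\|/\delta^{3/2}$.

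If it ends because $V(\hat z)\le\sqrt\delta\,\eta$, then (9) gives $W(\hat z)\le\eta+\|w'\|/\sqrt\delta$.

In both cases Proposition IV.3 and $\delta\ge e^{-cT^3}$ give (2) with $K\le e^{cT^4}$.

Initially $V\le\|y\|$, and every round except the last halves $V$. Each round costs $O(k_0p^2)$ operations, and forming the matrix in line 1 costs $O(p^3)$. ∎

## V. Sparse Recovery from $2s+\varepsilon p$ Measurements

We now solve Problem II.2. Let $\xi^{[s]}$ be a best $s$-sparse approximation of $\xi$.

**Theorem V.1 (Uniform $\ell_2/\ell_2$ recovery).** *Let $p$ be sufficiently large in terms of $\varepsilon$, and let $2s+\varepsilon p\le m<p$. There is $A\in\mathbb R^{m\times p}$ with orthonormal rows, together with a polynomial-time decoder, such that the following holds. For all $\xi\in\mathbb R^p$ and $\nu\in\mathbb R^m$, the decoder maps $b=A\xi+\nu$ to $\hat\xi$ with*
$$\|\hat\xi-\xi\|\le K\|\xi-\xi^{[s]}\|+(K+1)\|\nu\|+\eta.$$

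*Proof.* Apply Theorem IV.1 with $n=p-m$. Let the rows of $A$ be an orthonormal basis of the orthogonal complement of the range of $C$. Put $y=A^Tb$ and $x=-C^T\xi$. Since $A^TA=I-CC^T$,
$$y=Cx+\xi^{[s]}+(\xi-\xi^{[s]}+A^T\nu).$$
This has the form (1). Compute $\hat x$ and return $\hat\xi=y-C\hat x$. Then $\hat\xi-\xi=C(x-\hat x)+A^T\nu$, and (2) gives the bound. ∎

**Remark V.2.** For any fixed ratio $s/p\in(0,1/2)$, the number of measurements per nonzero entry can thus be made arbitrarily close to $2$. Fewer than $2s$ measurements cannot distinguish all $s$-sparse vectors.

## VI. Computing the Matrices

The theorems above treat the matrices as fixed in advance. We show here that the sample spaces can be computed efficiently.

**Proposition VI.1.** *Let $t$ be a sufficiently small absolute constant. For fixed $T$ and $5\le D\le T-2$, the orthogonal projector onto $\mathcal L_D$ can be approximated within $2^{-B}$ in time polynomial in $N$ and $B$.*

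*Proof.* We may work with $L_D$, whose sample vectors form the complexification of $\mathcal L_D$. On $P_v$, Cauchy's formula gives
$$f=q_v+\sum_ah_{v,a}.$$
Here $q_v$ is a polynomial of degree at most $D$. The function $h_{v,a}$ is holomorphic outside the hole centered at $a$ and vanishes at infinity.

The function $g_{v,a}=f-h_{v,a}$ extends over that hole. Comparing Laurent coefficients, the gluing conditions are equivalent to
$$h_{v,a}(\zeta)=g_{v',a'}\Big(a'+\frac{t^2}{\zeta-a}\Big)-g_{v',a'}(a'),\qquad g_{v,a}(a)=g_{v',a'}(a')\tag{10}$$
for all ordered pairs of glued holes.

Let $\|h\|_\infty$ be the largest supremum of the $|h_{v,a}|$ outside their holes. The Schwarz lemma gives $|h_{v,a}(\zeta)|\le t\|h\|_\infty/|\zeta-a|$. The first equations in (10) are therefore a fixed-point equation for $h$ with contraction factor at most $10t/(1-t)<1/2$. They determine $h$ linearly from $q$.

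The iterates extend holomorphically to $|\zeta-a|\ge t/2$, with bounds independent of $N$. Their coefficients in $t/(\zeta-a)$ thus decay geometrically. Hence $O(B)$ iterations on series with $O(B)$ terms give $B$ bits of accuracy.

The second equations in (10) are linear constraints on $q$. Polynomials of degree at most five can take arbitrary values at the six centers. For such polynomials,
$$g_{v,a}(a)=q_v(a)+O\big(t\max_{v'',a''}|q_{v''}(a'')|\big).$$
For small $t$, the constraint map consequently has a right inverse bounded in the maximum norm. Its kernel can be computed with polynomially many bits.

It remains to bound the conditioning of sampling on this kernel. The coefficients of $q_v$ are bounded by the maximum of $|f|$ on $|\zeta|=7/2$. The proof of (7) applies to a single disk centered at any point of that circle, and gives $u\le M+cT\log p$ there. By (6), some sample point has $u>M-H_1$. The smallest singular value of the sampling map is therefore at least $1/\mathrm{poly}(p)$, and the projector can be computed to the stated accuracy. ∎

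The subspace $\mathcal K$ can be drawn as the kernel of an $N\times p$ Gaussian matrix. The matrix $C$ and the matrices in line 1 are then obtained by linear algebra.

## VII. Conclusions

We have shown that noise stability and polynomial-time decoding are compatible with redundancy arbitrarily close to the Singleton bound, for worst-case sparse errors over the reals. Expansion of the underlying surface makes the zero count of algebraic codes quantitative. This supplies both a restricted eigenvalue and an error locator, and with them the projected descent of [1] converges.

The result is asymptotic. The constant $\exp(c/\varepsilon^4)$ is far too large for practical use, and we have not carried out a rounding-error analysis of the decoder. It remains to find the best dependence on $\varepsilon$, to replace the random subspace by an explicit one, and to decode in nearly linear time.

## References

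[1] Y. Shoukry and P. Tabuada, "Event-triggered state observers for sparse sensor noise/attacks," arXiv:1309.3511, 2013.

[2] E. Candès and T. Tao, "Decoding by linear programming," *IEEE Trans. Inf. Theory*, 2005.

[3] H. Fawzi, P. Tabuada and S. Diggavi, "Secure estimation and control for cyber-physical systems under adversarial attacks," *IEEE Trans. Autom. Control*, 2014.

[4] J. K. Wolf, "Redundancy, the discrete Fourier transform, and impulse noise cancellation," *IEEE Trans. Commun.*, 1983.

[5] A. Moitra, "Super-resolution, extremal functions and the condition number of Vandermonde matrices," *STOC*, 2015.

[6] E. Candès and P. Randall, "Highly robust error correction by convex programming," *IEEE Trans. Inf. Theory*, 2008.

[7] T. Blumensath and M. Davies, "Iterative hard thresholding for compressed sensing," *Appl. Comput. Harmon. Anal.*, 2009.

[8] V. Guruswami, J. Lee and A. Wigderson, "Euclidean sections of $\ell_1^N$ with sublinear randomness and error-correction over the reals," *RANDOM*, 2008.

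[9] S. Foucart, A. Pajor, H. Rauhut and T. Ullrich, "The Gelfand widths of $\ell_p$-balls for $0<p\le1$," *J. Complexity*, 2010.

[10] C. Dwork, F. McSherry and K. Talwar, "The price of privacy and the limits of LP decoding," *STOC*, 2007.

[11] Y. Wang, "Random matrices and erasure robust frames," *J. Fourier Anal. Appl.*, 2018.

[12] K. Do Ba, P. Indyk, E. Price and D. Woodruff, "Lower bounds for sparse recovery," *SODA*, 2010.

[13] F. Krzakala, M. Mézard, F. Sausset, Y. Sun and L. Zdeborová, "Statistical-physics-based reconstruction in compressed sensing," *Phys. Rev. X*, 2012.

[14] D. Donoho, A. Javanmard and A. Montanari, "Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing," *IEEE Trans. Inf. Theory*, 2013.

[15] V. Guruswami and P. Indyk, "Linear-time encodable/decodable codes with near-optimal rate," *IEEE Trans. Inf. Theory*, 2005.

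[16] V. D. Goppa, "Codes on algebraic curves," *Soviet Math. Dokl.*, 1981.

[17] R. Pellikaan, "On decoding by error location and dependent sets of error positions," *Discrete Math.*, 1992.

[18] P. Buser, "Cubic graphs and the first eigenvalue of a Riemann surface," *Math. Z.*, 1978.

[19] G. Stampacchia, "Le problème de Dirichlet pour les équations elliptiques du second ordre à coefficients discontinus," *Ann. Inst. Fourier*, 1965.

[20] B. Kashin, "Diameters of some finite-dimensional sets and classes of smooth functions," *Izv. Akad. Nauk SSSR*, 1977; A. Garnaev and E. Gluskin, "On widths of the Euclidean ball," *Soviet Math. Dokl.*, 1984.

[21] P. Jain, A. Tewari and P. Kar, "On iterative hard thresholding methods for high-dimensional M-estimation," *NIPS*, 2014; J. Shen and P. Li, "A tight bound of hard thresholding," *JMLR*, 2018.

[22] N. Alon, "Explicit expanders of every degree and size," *Combinatorica*, 2021.
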